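# Filling volume minimality in high dimensions under arbitrary negative pinching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study fillings of compact regions in a simply connected $n$-manifold whose sectional curvature lies in $[-b^2,-1]$, where $b$ is arbitrary and $n$ is large in terms of $b$. We prove that every filling has at least $1-e^{-cn}$ times the volume of the region, with $c=c(b)>0$. If the Ricci curvature is also sufficiently pinched, then every region is a strict minimal filling. The constants do not depend on the region or on derivatives of the curvature, and the topology of the filling is unrestricted.

## 1. Introduction

### 1.1. Filling minimality in negative curvature

Let $X$ be a complete simply connected Riemannian $n$-manifold of nonpositive curvature, with distance $d$. A *region* is a compact connected $n$-dimensional submanifold $D\subset X$ with smooth boundary.

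**Definition 1.1** (Filling minimality). A *filling* of $D$ is a compact connected Riemannian $n$-manifold $N$, orientable or not, such that $\partial N=\partial D$ and
$$d_N(x,y)\ge d(x,y)\qquad\text{for all }x,y\in\partial D .$$
We call $D$ a *minimal filling* if $\operatorname{Vol}N\ge\operatorname{Vol}D$ for every filling $N$. It is a *strict minimal filling* if, moreover, equality forces an isometry $N\to D$ fixing the boundary.

The intrinsic distance of $D$ is at least $d$. Our results therefore also hold for the definition that uses intrinsic distances.

The following conjecture is stated in the survey of Croke and Katz [CK, Conjecture 3.9].

**Conjecture 1.2.** *If $X$ is negatively curved and $n\ge3$, then every region in $X$ is a minimal filling.*

For strictly convex regions this is part of the conjecture of Burago and Ivanov [BI1] that simple manifolds are strict minimal fillings.

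Gromov [Gr] treated Euclidean regions. For negatively curved symmetric spaces, Conjecture 1.2 follows from the work of Besson, Courtois and Gallot [BCG]. Burago and Ivanov proved strict minimality for metrics close to the Euclidean metric [BI1] and to the real hyperbolic metric [BI2]. Ruan [Ru] did the same near the complex, quaternionic and Cayley hyperbolic metrics. In [BI2] and [Ru] the perturbation is small in a $C^r$ norm, by an amount depending on the diameter of the region. The recent paper [TB] extends the almost Euclidean theorem to thin bands. See [Iv] for a survey.

Strictly convex regions in $X$ are boundary rigid by the theorem of Stefanov, Uhlmann and Vasy [SUV]. Their method needs equality of the boundary distances, so it does not apply to fillings.

### 1.2. Statements of main results

We assume no proximity to a model metric, and we allow any pinching constant.

**Theorem 1.3.** *For every $b\ge1$ there are $n_0$ and $c>0$ with the following property. Let $X$ be complete and simply connected, of dimension $n\ge n_0$, with $-b^2\le K\le-1$. Then every filling $N$ of every region $D\subset X$ satisfies*
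$$\operatorname{Vol}N\ge(1-e^{-cn})\operatorname{Vol}D .$$

**Theorem 1.4.** *For every $b\ge1$ there are $n_0$ and $\varepsilon>0$ with the following property. Let $X$ be complete and simply connected, of dimension $n\ge n_0$, with $-b^2\le K\le-1$ and*
$$\operatorname{Ric}\ge-(1+\varepsilon)(n-1).\tag{1.1}$$
*Then every region in $X$ is a strict minimal filling.*

Condition (1.1) restricts only averages of sectional curvatures.

**Corollary 1.5.**

1. *For large $m$, the symmetric metrics of $\mathbb C\mathbf H^m$ and $\mathbb H\mathbf H^m$ have uniform $C^2$-neighborhoods in which all regions, of all sizes, are strict minimal fillings.*
2. *Every complete simply connected manifold $Y^k$ with $-b^2\le K\le-1$ is a totally geodesic submanifold of a manifold with the same curvature bounds in which all regions are strict minimal fillings.*

**Remark.** We do not prove Conjecture 1.2 in full. The dimension must be large in terms of $b$, and without (1.1) we have not removed the term $e^{-cn}$. Condition (1.1) is used only in Lemma 5.3.

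### 1.3. Plan of the proof

As in [BI1, BI2, Ru], we map $N$ into a space of functions, project to $X$, and then compress.

1. Section 2 derives the theorems from the existence of a volume non-increasing map $N\to X$.
2. Section 3 studies the distance to the exponential image of a tangent half-space. When the half-space moves, the deviation from the Euclidean variation formula is bounded by a multiple of a term with a favorable sign. This holds for every pinching constant.
3. Section 4 uses these distances to attach a support function to each point of $N$. The projection is the zero of its first spherical harmonic. In Euclidean space this is the classical formula for the Steiner point, and the projection of [BI1] is also a first harmonic.
4. Section 5 shows that the projection is single-valued where we need it.
5. Section 6 adapts the compression trick of Burago and Ivanov. In high dimensions, compression disposes of all the points where the projection is undefined.

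Throughout, $-b^2\le K\le-1$. The letters $c,C$ denote positive constants depending only on $b$, which may change from line to line. We will fix a small $\kappa=\kappa(b)$ and then take $n$ large. The constants $c,C$ depend on neither $\kappa$ nor $n$. For linear maps, $|\cdot|$ is the Hilbert–Schmidt norm and $\|\cdot\|$ is the operator norm. Unit spheres carry their uniform probability measures.

## 2. Proof of the theorems

Fix $o\in X$ and write the volume form as $j(\theta,r)\,dr\,d\theta$ in polar coordinates at $o$. Put
$$\mathfrak m(\theta,r)=\int_0^r j(\theta,s)\,ds .$$
For $\lambda\in[0,1]$, let $\mathcal C_\lambda:X\to X$ preserve $\theta$ and multiply $\mathfrak m$ by $\lambda$. Then $\mathcal C_1=\mathrm{Id}$ and $\mathcal C_0\equiv o$. For $\lambda>0$, the map $\mathcal C_\lambda$ is a homeomorphism, smooth away from $o$, which multiplies volumes by $\lambda$.

Sections 3–6 prove the following statement.

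**Proposition 2.1.** *Let $n\ge n_0(b)$ and let $N$ be a filling of $D$. There are $\lambda\in[1-e^{-cn},1]$ and a continuous map $F:N\to X$ with the following properties.*

1. *$F=\mathcal C_\lambda$ on $\partial N$.*
2. *Outside $F^{-1}(o)$, the map $F$ is locally Lipschitz and $\operatorname{Jac}F\le1$ almost everywhere. We set $\operatorname{Jac}F=0$ on $F^{-1}(o)$.*
3. *If (1.1) holds with a suitable $\varepsilon=\varepsilon(b)$, then $\lambda=1$. If in addition $\operatorname{Jac}F=1$ almost everywhere on $N$, then $F$ is 1-Lipschitz.*

*Proof of Theorems 1.3 and 1.4.* For each interior point $y$ of $\mathcal C_\lambda(D)$, the mod 2 cycle $\mathcal C_\lambda(\partial D)$ does not bound in $X\setminus\{y\}$. Hence $F(N)\supset\mathcal C_\lambda(D)$. The area formula gives
$$\lambda\operatorname{Vol}D\le\int_N\operatorname{Jac}F\le\operatorname{Vol}N .$$
This proves Theorem 1.3 and the inequality in Theorem 1.4.

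Suppose that (1.1) holds and $\operatorname{Vol}N=\operatorname{Vol}D$. Then $\operatorname{Jac}F=1$ almost everywhere, so $F$ is 1-Lipschitz. Almost every point of $D$ has exactly one preimage. The open set $F^{-1}(X\setminus D)$ has measure zero and is therefore empty.

Thus $F:N\to D$ is a 1-Lipschitz, volume-preserving surjection which is the identity on the boundary. Such a map is an isometry by [BI1, Lemma 9.1]; compare [Ru, Section 2]. ∎

*Proof of Corollary 1.5.* The symmetric metrics have $K\in[-4,-1]$, and their Ricci curvatures are $-(n+2)$ and $-(n+8)$. After a slight rescaling, nearby metrics satisfy the hypotheses of Theorem 1.4 with $b=3$.

For the second assertion, give $\mathbb R\mathbf H^m\times Y$ the metric $g_{\mathbb R\mathbf H^m}+\cosh^2(r)\,g_Y$, where $r$ is the distance from a point of $\mathbb R\mathbf H^m$. The fiber $r=0$ is totally geodesic. The curvature tensor is that of constant curvature $-1$, plus a tensor on $TY$ with sectional curvatures
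$$\frac{K_Y+1}{\cosh^2r}\in[1-b^2,0].$$
Hence $-b^2\le K\le-1$ and $\operatorname{Ric}\ge-(n-1)-b^2k$. Theorem 1.4 applies for large $m$. ∎

## 3. General setup and computations

**Notation 3.1.** For $p\ne x$, let $w_x(p)\in T^1_xX$ be the direction from $x$ to $p$. For $v\in T^1_xX$, define a half-space and the *deficit* of $p$ by
$$\Pi(x,v)=\exp_x\{\xi:\langle\xi,v\rangle\le0\},\qquad \Delta(p,x,v)=d(p,x)-d(p,\Pi(x,v)).$$
The deficit is nonnegative and locally Lipschitz. It vanishes when $w_x(p)=v$, because $\exp_x^{-1}$ is 1-Lipschitz.

We identify the tangent spaces along a geodesic by parallel transport. We will use the following standard comparison facts, whose constants are independent of $n$.

**(C1)** Let $f=d(p,\cdot)$. Where $f\ge1$, we have $g-df^2\le\operatorname{Hess}f\le2b\,g$. Consequently, if $f(x)\ge2$, $|\xi|\le1$ and $w=w_x(p)$, then
$$f(\exp_x\xi)\ge f(x)-\langle w,\xi\rangle+\tfrac12\big(|\xi|^2-\langle w,\xi\rangle^2\big)-C|\xi|^3 .$$

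**(C2)** Let $q=\exp_xy$ with $|y|\le10$. Put $A=d_y\exp_x$ and $H=\operatorname{Hess}_x\frac12d(q,\cdot)^2$. All singular values of $A$ are at least $1$, and
$$\|A-I\|+\|H-I\|\le C|y|^2,\qquad \langle Hv,v\rangle\ge1+c|y|^2\quad\text{for unit }v\perp y .$$
Along $s\mapsto\exp_x(sy)$, the Jacobi field with initial data $(\xi,-H\xi)$ vanishes at $s=1$. So the field with initial data $(\xi,0)$ has value $AH\xi$ there.

**(C3)** If $p,p'$ subtend the angle $\alpha$ at $x$, then
$$d(p,p')\ge d(p,x)+d(p',x)+2\log\sin(\alpha/2).$$
If $\alpha\ge\pi/2$, then the segment $[p,p']$ passes within distance $C(\pi-\alpha)$ of $x$.

**Lemma 3.2.** *Suppose that $d(p,x)\ge100$ and $\Delta=\Delta(p,x,v)\le8$.*

1. *$|w_x(p)-v|^2\le C\Delta$.*
2. *There is a nonempty compact set $\mathcal N$ of vectors $e\in T_xX$ satisfying*
$$\langle e,v\rangle\ge c\Delta,\qquad |e|\le C\Delta,$$
*with the following property. If $x$ moves with velocity $\xi$ and $v$ is parallel, then the right derivative of $d(p,\Pi(x,v))$ is $-\max_{e\in\mathcal N}\langle v+e,\xi\rangle$.*

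*Proof.* Let $q=\exp_xy$ be any point of $\Pi(x,v)$ nearest to $p$, and let $\nu=w_q(p)$. Then $y\perp v$ and $A^T\nu=\mu v$ for some $\mu\ge1$. Since $Ay=y$, the triangle $xqp$ has a right angle at $q$. By comparison,
$$\cosh d(p,x)\ge\cosh d(p,q)\cosh|y| .$$
Hence $\Delta\ge\log\cosh|y|$ and $|y|\le9$. Together with the upper Hessian bound in (C1), this gives
$$c|y|^2\le\Delta\le C|y|^2 .$$
By (C2), $|\mu-1|+|\nu-v|\le C|y|^2$. By (C1), $|w_x(p)-\nu|\le C|y|$. The first assertion follows.

Now move $x$ with velocity $\xi$, keeping $v$ and $y$ parallel. Then $q$ has velocity $AH\xi$, so $d(p,q)$ has derivative
$$-\langle\nu,AH\xi\rangle=-\langle\mu Hv,\xi\rangle .$$
The vector $e=\mu Hv-v$ satisfies the required bounds by (C2). Let $\mathcal N$ consist of these vectors, one for each nearest point $q$. The second assertion follows by differentiating the minimum of a compact family of smooth functions. ∎

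## 4. The construction

### 4.1. Support functions

Let $S$ be a sphere centered at $o$ which encloses $D$ and satisfies
$$d(S,D)\ge\operatorname{diam}N+n+102 .$$
Let $\mathcal L$ be the set of functions $\phi:S\to\mathbb R$ satisfying
$$\phi(p)=\sup_{q\in S}\big(d(p,q)-\phi(q)\big),\tag{4.1}$$
with the supremum metric. These functions are 1-Lipschitz, and
$$d(p,q)\le\phi(p)+\phi(q).\tag{4.2}$$
By Isbell's theorem [Is], the space $\mathcal L$ is injective: a 1-Lipschitz map into $\mathcal L$ from a subset of any metric space has a 1-Lipschitz extension to the whole space.

Write $d_x=d(x,\cdot)|_S$. Geodesics extend to $S$, so for $x$ inside $S$ we have $d_x\in\mathcal L$ and $\|d_x-d_{x'}\|_\infty=d(x,x')$ for all $x'\in X$. The map $z\mapsto d_z$ is 1-Lipschitz on $\partial N$ with respect to $d_N$. Extend it to a 1-Lipschitz map $z\mapsto\phi_z$ from $N$ to $\mathcal L$, and put
$$\rho(z,x)=\|\phi_z-d_x\|_\infty=\max_S\,(d_x-\phi_z).$$
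The second equality follows from (4.1) and the triangle inequality. From now on we work on the set $\{\rho<2\}\subset N\times X$. There $x$ lies inside $S$ and $d(x,S)\ge n+100$.

**Definition 4.1.** For $v\in T_x^1X$ and $0\le t\le\kappa\le\frac12$, let
$$\sigma(z,x,v,t)=\max_{p\in S}\big[d(p,x)-(1-t)\Delta(p,x,v)-\phi_z(p)\big].$$

This function is locally Lipschitz, 1-Lipschitz in $z$, and convex in $t$. Testing with the point $p$ in direction $v$ gives $\sigma\ge-\rho$. On the other hand, $\sigma\le\rho-(1-t)\Delta$ at a maximizer $p$. Thus every maximizer satisfies
$$|\sigma|\le\rho,\qquad\Delta\le8,\qquad\phi_z(p)\le d(p,x)-\sigma .\tag{4.3}$$
Wherever $\partial_t\sigma$ exists, it equals the deficit of every maximizer. We denote it by $\Delta$.

**Lemma 4.2.** *Let $\kappa$ be small. At a point of differentiability of $\sigma$, write $\nabla_x\sigma=-(v+a)$, where $v$ is kept parallel. Then*
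$$\langle a,v\rangle\ge c\Delta,\qquad|a|\le C\kappa\sqrt\Delta+C\Delta .$$

*Proof.* Fix a maximizer $p$. The function
$$t\,d(p,x)+(1-t)\,d(p,\Pi(x,v))-\phi_z(p)$$
touches $\sigma$ from below. Comparing directional derivatives and using Lemma 3.2, we see that $a$ lies in the convex hull of the vectors
$$t\,(w_x(p)-v)+(1-t)e,\qquad e\in\mathcal N .$$
Since $\langle w_x(p)-v,v\rangle=-\frac12|w_x(p)-v|^2\ge-C\Delta$, both bounds follow. ∎

### 4.2. Derivative estimates

Let $m(t)$ be the probability density on $[0,\kappa]$ proportional to $t^4(\kappa-t)^4$. Let $\mathbb E$ denote the average over uniform $v$ and over $t$ with density $m$. Note that
$$\big(\mathbb E|m'/m|^4\big)^{1/4}\le C/\kappa.\tag{4.4}$$
Define a vector $W(z,x)\in T_xX$ and two functions of $(z,x)$ by
$$W=n\,\mathbb E[\sigma v],\qquad h=n\,\mathbb E\sigma,\qquad G=n\,\mathbb E\Delta=-n\,\mathbb E\Big[\frac{m'}m\,\sigma\Big].$$
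The last expression shows that the nonnegative function $G$ is locally Lipschitz. This is the purpose of the parameter $t$.

By (4.3), if $z\in\partial N$ and $x=z$, then $\rho$, $W$, $h$ and $G$ all vanish.

**Proposition 4.3.** *Let $n\ge\kappa^{-5}$ and $\mathcal U=\{\rho<2,\ G<1/\kappa\}$. Write*
$$\partial_zW=E,\qquad\nabla_xW=-(I+B),\qquad\partial_zh=n\ell .$$
*Almost everywhere on $\mathcal U$ the following hold.*

1. *$|E|^2\le n(1-|\ell|^2)$.*
2. *$\operatorname{tr}B\ge cG$ and $|B|\le C\kappa\sqrt G$.*
3. *$|\nabla_xh|+|\nabla_xG|\le C\sqrt{nG}$ and $|\partial_zG|\le Cn/\kappa$.*

*Proof.* Parallel transport preserves the uniform measure, so we may differentiate under $\mathbb E$. We have
$$E=n\,\mathbb E[v\otimes\partial_z\sigma],\qquad\ell=\mathbb E\,\partial_z\sigma,\qquad|\partial_z\sigma|\le1 .$$
The functions $1,\sqrt n\,v_1,\dots,\sqrt n\,v_n$ are orthonormal, so Bessel's inequality gives (1).

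Next, $B=n\,\mathbb E[v\otimes a]$, and Lemma 4.2 gives the trace bound. Since $\Delta\le8$, the same lemma and Hölder's inequality give, for any function $\psi(v,t)$,
$$\mathbb E\big[|\psi|\,|a|\big]\le C\|\psi\|_{L^4}\Big(\kappa\sqrt{G/n}+(G/n)^{3/4}\Big)\le C\kappa\,\|\psi\|_{L^4}\sqrt{G/n}.\tag{4.5}$$
Here we used $G/n\le\kappa^4$.

If $\Lambda$ is a matrix with $|\Lambda|=1$, then $\mathbb E|\Lambda v|^4\le3/n^2$. Taking $\psi=|\Lambda v|$ in (4.5) gives the bound on $|B|$ by duality. Taking $\psi=1$ and $\psi=m'/m$ bounds $\nabla_xh$ and $\nabla_xG$. The bound on $\partial_zG$ follows from (4.4). ∎

For small $\kappa$, assertion (2) implies
$$|B|\le\tfrac12,\qquad\log\det(I+B)\ge\operatorname{tr}B-|B|^2\ge cG .\tag{4.6}$$

## 5. Uniqueness of the projection

Put $G_0=\kappa^{-1/2}$. Call a pair $(z,x)$ *admissible* if
$$\rho<2,\qquad|h|<2,\qquad G<3G_0 .$$

We use Lévy's inequality [MS]: if a subset of $S^{n-1}$ has measure at least $\frac12$, then the complement of its angular $s$-neighborhood has measure at most $e^{-(n-2)s^2/2}$.

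**Lemma 5.1.** *Let $(z,x)$ be admissible.*

1. *Given $0<\eta<1$, let $T_x$ be the set of unit vectors $v$ at $x$ for which some $p\in S$ satisfies*
$$|w_x(p)-v|\le\eta,\qquad\phi_z(p)\le d(p,x)+\eta .$$
*If $n$ is large in terms of $b$ and $\eta$, then $T_x$ has measure at least $\eta/4$.*
2. *If $n$ is large in terms of $b$, then $\rho(z,x)\le1$.*

*Proof.* Since $\sigma\le2$ and $\mathbb E\sigma\ge-2/n$, the event $\sigma\ge-\eta$ has probability at least $(\eta-2/n)/3$. By Lemma 3.2, the event that some maximizer has $|w_x(p)-v|>\eta$ has probability at most $CG_0/(n\eta^2)$. Now (4.3) gives the first assertion.

For the second, take $\eta=1/100$ and choose $q\in S$ with $d(q,x)-\phi_z(q)=\rho$. For large $n$, some $v\in T_x$ has $\langle v,w_x(q)\rangle\le\eta$. The corresponding point $p$ and the point $q$ subtend an angle $\alpha$ at $x$ with $\cos\alpha\le2\eta$. By (4.2) and (C3),
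$$\rho\le\eta-2\log\sin(\alpha/2)\le\eta+\log\frac2{1-2\eta}<1. \qquad ∎$$

In particular, two admissible pairs $(z,x)$ and $(z,x')$ satisfy $d(x,x')\le2$.

**Lemma 5.2.** *There is $\delta_0=\delta_0(b)\in(0,1)$ with the following property. If $(z,x)$ and $(z,x')$ are admissible and $\delta=d(x,x')\le\delta_0$, then $\delta^2\le CG_0/n$.*

*Proof.* Let $u=\exp_x^{-1}x'$, and identify the tangent spaces along $[x,x']$. Choose maximizers $p$ for $(z,x,v,t)$ and $p'$ for $(z,x',-v,t)$. Denote their values by $\sigma,\sigma'$ and their deficits by $\Delta,\Delta'$. We claim that
$$\sigma+\sigma'\le\langle v,u\rangle+\tfrac14\langle v,u\rangle^2-\tfrac18\delta^2+C(\Delta+\Delta').\tag{5.1}$$

Put
$$\theta=|w_x(p)-v|+|w_{x'}(p')+v|,\qquad\tau=\delta+\theta .$$
Lemma 3.2 gives $\theta^2\le C(\Delta+\Delta')$. Since $\sigma+\sigma'\le4$, it suffices to prove (5.1) when $\theta$ is smaller than a constant depending on $b$.

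By (C1), the points $p,p'$ subtend an angle of at least $\pi-C\tau$ at $x$. By (C3), there is $q\in[p,p']$ with $d(q,x)\le C\tau$. Let $\xi=\exp_x^{-1}q$ and $\xi'=\exp_{x'}^{-1}q$. The covariant derivative of $\exp_x^{-1}q$ with respect to $x$ is $-H$, so (C2) gives
$$\xi-\xi'=u+O(\tau^3).$$

Apply (C1) to $d(p,q)$ and $d(p',q)$ and add. Writing $\perp$ for the component orthogonal to $v$, we obtain
$$\begin{aligned}d(p,p')-d(p,x)-d(p',x')&\ge-\langle v,\xi-\xi'\rangle+\tfrac12\big(|\xi^\perp|^2+|\xi'^\perp|^2\big)-C\theta\tau-C\tau^3\\&\ge-\langle v,u\rangle+\tfrac14|u^\perp|^2-\tfrac18\delta^2-C\theta^2,\end{aligned}$$
provided that $\delta_0$ is small. The left side is at most $-\sigma-\sigma'$ by (4.2) and (4.3). This proves (5.1).

Averaging (5.1) gives
$$-\frac4n\le\frac{\delta^2}{4n}-\frac{\delta^2}8+\frac{CG_0}n,$$
and the lemma follows. ∎

**Lemma 5.3.** *There is $\varepsilon=\varepsilon(b)>0$ with the following property. If (1.1) holds and $n$ is large, then any two admissible pairs $(z,x)$ and $(z,x')$ satisfy $d(x,x')<\delta_0$.*

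*Proof.* Suppose that $\delta_0\le d(x,x')\le2$. We choose a radius $r$ large, then $\eta$ and $\varepsilon$ small, and then $n\ge r$ large. We write $o(1)$ for quantities which these choices make arbitrarily small, uniformly in terms of $b$.

For $v'\in T^1_{x'}X$, put $y(v')=\exp_{x'}(rv')$. Discard from $T_{x'}$ the vectors with $|\langle v',w_{x'}(x)\rangle|>\eta$. The remaining set has measure at least $\eta/5$. On it, comparison with the hyperbolic law of cosines gives
$$\beta_0\le d(x,y(v'))-r\le2,\qquad\beta_0:=\tfrac12\log\cosh\delta_0 .$$
Hence there are $\beta\in[\beta_0,2]$ and a set $T'\subset T_{x'}$ of measure at least $\eta^2/15$ on which
$$|d(x,y(v'))-r-\beta|\le\eta .$$

Let $\Theta\subset T_x^1X$ be the set of directions from $x$ to $y(T')$. The sphere of radius $r$ about $x'$ is a radial graph as seen from $x$, and its normals make an angle $o(1)$ with the rays from $x$. We estimate the area of $y(T')$ from below by Günther's comparison at $x'$, and from above by Bishop's comparison at $x$. With $k=\sqrt{1+\varepsilon}$, this gives
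$$\frac{\eta^2}{15}\sinh^{n-1}r\le2\,|\Theta|\left(\frac{\sinh k(r+\beta+\eta)}k\right)^{n-1},$$
where $|\Theta|$ is the measure of $\Theta$. Therefore $|\Theta|\ge e^{-n(\beta+o(1))}$.

By Lévy's inequality, the $(\sqrt{2\beta}+o(1))$-neighborhood of $\Theta$ has measure greater than $\frac12$. So does the $o(1)$-neighborhood of $-T_x$. Thus there are $v\in T_x$ and $v'\in T'$ with
$$\angle\big(v,w_x(y(v'))\big)\ge\pi-\sqrt{2\beta}-o(1).$$

Let $p,p'\in S$ correspond to $v,v'$ as in Lemma 5.1. Let $y'$ be the point of $[x',p']$ at distance $r$ from $x'$. Then
$$d(y',y(v'))\le C\eta e^{br}=o(1),$$
and $x,p'$ subtend an angle $\pi-o(1)$ at $y'$. It follows that $y(v')$ and $p'$ subtend an angle $o(1)$ at $x$. By (C3) it also follows that
$$d(p',x)\ge d(p',x')+\beta-o(1).$$
Applying (C3) at $x$, and then (4.2), we find
$$\beta+2\log\cos\sqrt{\beta/2}-o(1)\le d(p,p')-d(p,x)-d(p',x')\le2\eta .$$
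The function $\beta+2\log\cos\sqrt{\beta/2}$ has a positive minimum on $[\beta_0,2]$, because $\tan s<2s$ on $(0,1]$. This is a contradiction. ∎

We now define an open set $\mathcal O\subset\mathcal U$.

- For Theorem 1.3, it consists of the admissible pairs with $\rho<\delta_0/2$.
- For Theorem 1.4, it consists of all admissible pairs.

In both cases, $(z,x),(z,x')\in\mathcal O$ implies $d(x,x')<\delta_0$.

**Proposition 5.4.** *For small $\kappa$ and large $n$, the set $\mathcal O\cap\{W=0\}$ is the graph of a locally Lipschitz map $P:N'\to X$. Here $N'\subset N$ is open and contains $\partial N$, and $P|_{\partial N}=\mathrm{Id}$.*

*Proof.* Let $\gamma$ be a unit speed geodesic segment with $\{z\}\times\gamma\subset\mathcal U$. By Proposition 4.3 and (4.6), the function $\sqrt G$ is $C\sqrt n$-Lipschitz along $\gamma$, and $\langle W,\dot\gamma\rangle$ has slope at most $-\frac12$. These statements hold first for almost every $(z,\gamma)$, and then for all by continuity.

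Let $(z,x),(z,x')\in\mathcal O$. By Lemmas 5.1 and 5.2, we have $\rho<2$ along $[x,x']$. As long as this segment stays in $\mathcal U$, we have on it
$$\sqrt G\le\sqrt{3G_0}+C\sqrt n\,d(x,x')\le C\kappa^{-1/4}.$$
For small $\kappa$ the right side is less than $\kappa^{-1/2}$, so the entire segment lies in $\mathcal U$. The slope bound then shows that $W(z,\cdot)$ has at most one zero in $\mathcal O$.

Suppose that $W(z,x)=0$ with $(z,x)\in\mathcal O$. On a small sphere of radius $s$ about $x$, the outward component of $W(z,\cdot)$ is at most $-s/2$. Since $W$ is $n$-Lipschitz in $z$, the field $W(z',\cdot)$ still points inward when $d_N(z,z')<s/(2n)$. It therefore has a zero inside the sphere. This proves that $N'$ is open and $P$ is locally Lipschitz. The boundary values were observed in Section 4.2. ∎

## 6. A compression trick

Let $\chi_1(h)=(1-h^2)_+$. Let $\chi_2(G)$ equal $1$ for $G\le G_0$, equal $0$ for $G\ge2G_0$, and be affine in between. For Theorem 1.4, put $\chi_3=1$. For Theorem 1.3, put
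$$\chi_3(\rho)=\big(1-e^{c_0n(\rho-\delta_0/4)}\big)_+,$$
where $c_0=c_0(b)>0$ is chosen below.

By Lemma 5.1(2), the product $\chi_1(h)\chi_2(G)\chi_3(\rho)$ has compact support in $\mathcal O$. Evaluate it at $(z,P(z))$ and extend by zero. This gives a Lipschitz function $\chi:N\to[0,1]$ with compact support in $N'$. Define
$$F(z)=\mathcal C_{\chi(z)}(P(z))\quad\text{for }z\in N',\qquad F(z)=o\quad\text{otherwise}.$$

*Proof of Proposition 2.1.* The map $F$ is continuous, and it is locally Lipschitz outside $F^{-1}(o)$. On $\partial N$ it equals $\mathcal C_\lambda$ with $\lambda=\chi_3(0)$. Thus $\lambda=1-e^{-c_0\delta_0n/4}$ for Theorem 1.3, and $\lambda=1$ for Theorem 1.4. It remains to estimate the Jacobian and examine equality.

**Step 1: differentiating along the graph.** The graph of $P$ has measure zero in $N\times X$, so the use of Proposition 4.3 on it needs justification.

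Mollify $(W,h,G,\rho)$ in local coordinates. The restrictions of the mollifications to the graph converge locally uniformly. Their partial derivatives, evaluated on the graph, are locally bounded, so a subsequence converges weak-\* in $L^\infty$. The bounds in Proposition 4.3 are closed convex conditions on these derivatives, and they depend continuously on the point. Hence the limits satisfy those bounds, as well as $|\partial_z\rho|,|\nabla_x\rho|\le1$. The chain rule also passes to the limit.

We keep the names $E,B,\ell$ for the limits. Almost everywhere on $N'$ we then have
$$dP=(I+B)^{-1}E,\qquad dh=n\ell+\nabla_xh\circ dP,$$
with the analogous formulas for $dG$ and $d\rho$.

**Step 2: the Jacobian.** Let $V=(\mathfrak m/j)\,\partial_r$. Since $\partial_r\log j\ge n-1$, we have
$$|V|\le\frac1{n-1}.$$
Moreover $\det d\mathcal C_\lambda=\lambda$ and $\partial_\lambda\mathcal C_\lambda=\lambda^{-1}d\mathcal C_\lambda(V)$. In orthonormal frames, the determinant formula for a rank one perturbation therefore gives
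$$\det dF=\chi\det dP+d\chi\big(\operatorname{adj}(dP)V\big)\tag{6.1}$$
almost everywhere outside $F^{-1}(o)$, where $\operatorname{adj}$ denotes the adjugate.

Put $J=(1-|\ell|^2)^{(n-1)/2}e^{-cG}$, with $c$ as in (4.6). Apply the inequality of arithmetic and geometric means to the singular values of $E$. By Proposition 4.3(1) and (4.6),
$$|\det dP|\le J,\qquad\|\operatorname{adj}(dP)\|\le\frac{\|\operatorname{adj}E\|\,\|I+B\|}{\det(I+B)}\le3J .$$
Since $dP\operatorname{adj}(dP)=(\det dP)I$, any covectors $\omega$ on $N$ and $\zeta$ on $X$ satisfy
$$\big|(\omega+\zeta\circ dP)\big(\operatorname{adj}(dP)V\big)\big|\le\frac Cn\,J\,(|\omega|+|\zeta|).$$
Insert this in (6.1) and use Proposition 4.3(3). For some $C_1=C_1(b)$,
$$\operatorname{Jac}F\le J\left[\chi+C_1|h|\Big(|\ell|+\sqrt{G/n}\Big)+\frac{C_1}\kappa\mathbf 1_{\{G\ge G_0\}}+\frac{C_1}n\chi_1\chi_2|\chi_3'|\right].\tag{6.2}$$

Choose $c_0=1/C_1$. Where $\chi>0$ we have $|\chi_3'|=c_0n(1-\chi_3)$. So the first and last terms in the bracket add up to $\chi_1\chi_2\le1-h^2$. The second term is at most $h^2+C|\ell|^2+CG/n$. Since $G_0=\kappa^{-1/2}$, we may take $\kappa$ so small that
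$$1+C_1/\kappa\le e^{cG_0/4}.$$
The bracket is then at most $\exp(C|\ell|^2+CG/n+cG/4)$. For large $n$ we conclude that
$$\operatorname{Jac}F\le\exp\Big(-\frac n4|\ell|^2-\frac c2G\Big)\le1 .\tag{6.3}$$

**Step 3: equality.** Suppose that $\chi_3=1$ and that $\operatorname{Jac}F=1$ almost everywhere on $N$. By (6.3), $\ell=0$ and $G=0$ almost everywhere. Now (6.2) reads $\operatorname{Jac}F\le\chi$, so $\chi\equiv1$ by continuity. Hence $N'=N$ and $F=P$.

Since $G=0$, we have $B=0$ and $dF=E$. A matrix with $|E|^2\le n$ and $|\det E|=1$ is orthogonal. Thus $F$ is 1-Lipschitz. ∎

**Remark.** The constants are chosen in the following order. The pinching $b$ determines $\delta_0$ and $c_0$, and $\delta_0$ determines $r$, $\eta$ and $\varepsilon$ in Lemma 5.3. The number $\kappa$ is chosen small enough for Lemma 4.2, (4.6), Proposition 5.4 and (6.3). The dimension bound $n_0$ is chosen last. None of these choices involves $X$, $D$ or $N$.
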